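\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pmo}{\{\pm 1\}}
\newcommand{\prg}{\ensuremath{\mathsf{PRG}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}{Definition}

\title{A simple generator for concentration bounds and signed majorities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gopalan, Kane and Meka proved that $\tilde O(\log(n/\eps))$ random bits
are enough to produce a string in $\pmo^n$ that
\begin{itemize}
\item obeys the Chernoff bound in every direction, up to an additive $\eps$;
\item fools every signed majority with error $\eps$.
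\end{itemize}
We give a short, elementary proof of both theorems. A single generator,
with seed-length $O(\log(n/\eps)\log\log(n/\eps))$, does both jobs and
fools all halfspaces. It repeats one dimension reduction step, and it
uses no pseudorandom object other than bounded independence. The
analysis is a second moment computation based on an expansion of Forbes
and Kelley. With one more lemma it covers Fourier shapes over any
alphabet, and saves a $\log\log$ factor over the later generator of
Gopalan, Kane and Meka for that class.
\end{abstract}

\section{Introduction}

A pseudorandom generator (\prg) replaces a long random string by one
computed from a short seed, in a way that a given class of tests cannot
detect. Among the most basic tests are those that look at a weighted sum
$\ip{w}{x}$ of the bits $x\in\pmo^n$. Sums with small integer weights can
be computed in logarithmic space, so the generators of
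\cite{Nisan92,INW94} fool them to polynomially small error with
$O(\log^2 n)$ bits. A non-explicit generator needs only $O(\log n)$.

A \emph{halfspace} is a test of the form $\ip{w}{x}\ge\theta$, with
$w\in\R^n$ and $\theta\in\R$. Many randomized algorithms use their random
bits only through a tail bound for such a test. Since that bound is
usually followed by a union bound, polynomially small error is the regime
of interest.

Gopalan, Kane and Meka \cite{GKM14} reached nearly logarithmic
seed-length in this regime for tail bounds and for halfspaces with weights
in $\{-1,0,1\}$. In a second paper \cite{GKM18} they handled all
halfspaces. Both arguments combine several generators, each designed for
part of the range of tests, and both call on \prg s for small space. The
purpose of this paper is to show that one step, repeated, suffices.

\subsection{Our results}

Throughout, $n\ge2$, $0<\eps\le1/2$, and $U$ denotes a uniformly random
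element of the domain under discussion.

\begin{definition}
A random variable $X$ \emph{$\eps$-fools} a class of complex-valued
functions if $|\E f(X)-\E f(U)|\le\eps$ for every $f$ in the class. A
generator does so if its output on a uniform seed does. It is
\emph{explicit} if it runs in time polynomial in $n$ and the seed-length.
\end{definition}

\subsubsection*{Derandomized Chernoff bounds}

\begin{thm}\label{thm:chernoff}
There is an explicit generator with seed-length
$O(\log(n/\eps)\log\log(n/\eps))$ whose output $X\in\pmo^n$ satisfies
\[
\Pr[\,|\ip{w}{X}|\ge t\,]\le 2e^{-t^2/2}+\eps
\]
for all unit vectors $w\in\R^n$ and all $t\ge0$.
\end{thm}

This is Theorem 1 of \cite{GKM14}, with the classical constants in the
tail. The proof there has a factor $(\log\log(n/\eps))^3$ in the
seed-length.

\subsubsection*{Fooling signed majorities}

A \emph{signed majority} is a halfspace with weights in $\{-1,0,1\}$. The
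next statement contains Theorem 2 of \cite{GKM14}.

\begin{thm}\label{thm:majority}
There is an explicit generator with seed-length
$O(\log(n/\eps)\log\log(n/\eps))$ whose output $X\in\pmo^n$ $\eps$-fools
signed majorities, and indeed all halfspaces. Moreover, for every
$v\in\{-1,0,1\}^n$, the statistical distance between $\ip{v}{X}$ and
$\ip{v}{U}$ is at most $\eps$.
\end{thm}

\subsubsection*{Fooling Fourier shapes}

Following \cite{GKM18}, a \emph{Fourier shape} on $\Sigma^n$ is a product
$f(x)=\prod_{j=1}^n f_j(x_j)$ with $f_j:\Sigma\to\C$ and $|f_j|\le1$. The
main example is $\exp(2\pi i\alpha\ip{v}{x})$. Both theorems above follow
by Fourier inversion from this one.

\begin{thm}\label{thm:shapes}
There is an explicit generator with seed-length
$O(\log(n/\eps)\log\log(n/\eps))$ that $\eps$-fools Fourier shapes on
$\pmo^n$.
\end{thm}

Section~\ref{sec:alphabet} extends Theorem~\ref{thm:shapes} to arbitrary
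alphabets. Nothing else depends on that section.

\subsection{Other related work}

The closest work is \cite{GKM18}, which contains the simplest earlier
proof of these results known to us. It fools Fourier shapes on $[M]^n$
with seed-length $O(\log(Mn/\eps)(\log\log(Mn/\eps))^2)$. Its ingredients
are an analytic lemma on products of $k$-wise independent complex
variables, a separate generator for shapes of high variance that is
amplified by a small-space \prg, a dimension reduction that needs
load-balancing estimates and enlarges the alphabet, and an alphabet
reduction that repairs this. Our proof of
Theorems~\ref{thm:chernoff}--\ref{thm:shapes} uses none of the four.

We do borrow several ideas. Total variance, the split into low and high
variance, and the passage from Fourier shapes to halfspaces come from
\cite{GKM18}. The map $x_j=y_jz_{h(j)}$ is the dimension reduction of
\cite{GKM14}, and raising the independence as the dimension falls goes
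back to \cite{KMN11,CRSW13,GMRTV12}. Leaving a pseudorandom set of
coordinates to be filled in later is the method of Ajtai and Wigderson
\cite{AW89}. Lemma~\ref{lem:expand}, and its use together with
Cauchy--Schwarz, are due to Forbes and Kelley \cite{FK18}, who built on
the ``bounded independence plus noise'' approach of \cite{HLV18}. Our
contribution is to make that argument work when whole buckets of
coordinates share one random sign, and to cover high variance inside the
same step.

Before \cite{GKM14}, seed-length $O(\log n+\log^2(1/\eps))$ was known for
halfspaces \cite{MZ13} and for signed sums in statistical distance
\cite{GMRZ13}. Lee \cite{Lee19} applied the Forbes--Kelley method to
real-valued products, using Fourier bounds that fail for complex-valued
ones. More recently, Krak \cite{Krak26} obtained optimal seed-length for
sums modulo a fixed integer, and the preprint \cite{OpenAI26} announces
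$\mathsf{L}=\mathsf{BPL}$. We make no use of these results.

\subsection{Overview of the construction}

We show how to produce $n=mq$ signs from $2m$ signs $z$ and a short seed.
Each output will depend on only one coordinate of $z$. A Fourier shape in
the output is then a Fourier shape in $z$, so we may analyze the step with
$z$ uniform and afterwards generate $z$ recursively. Let $V$ be the sum of
the variances of the factors $f_j$, and let $k$ be the amount of
independence used.

\paragraph{Small variance.}
Hash the coordinates into $m$ buckets and put $x_j=y_jz_{h(j)}$. Multiply
out the shape one coordinate at a time, and stop expanding a term once it
has degree $k$. Terms of lower degree are fooled exactly. The point is to
take the coordinates \emph{bucket by bucket}. The unexpanded remainder of
a term then involves no sign $z_b$ from an earlier bucket, so the term
averages to zero if one of its $k$ variables is alone in such a bucket.
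A term can survive only if its variables fall into at most $k/2$ buckets,
which is rare. This gives small error when $V\ll\sqrt{km}$, however
unevenly the variance is spread over the coordinates.

\paragraph{Large variance.}
Reserve one coordinate out of every $q$ and give it a sign of its own. If
$V\gg kq$, the reserved coordinates almost always carry a large variance,
and averaging over them makes the expectation tiny whatever the other
coordinates do.

\medskip
Once $m\gg kq^2$ the two ranges overlap, and the step works for every
shape. This allows $q$ to be a fixed power of $n/\log(n/\eps)$, so
$O(\log\log n)$ steps are enough.

\section{Preliminaries}\label{sec:prelims}

We use the following notation.
\begin{itemize}
\item Logarithms are to base $2$, and $\ln$ is the natural logarithm.
\item $\Sigma$ is the group $\pmo^d$ under coordinate-wise multiplication.
Only $d=1$ is needed before Section~\ref{sec:alphabet}.
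\item A random string, or function, is \emph{$k$-wise uniform} if any $k$
of its entries are independent and uniform.
\item For a Fourier shape $f=\prod_jf_j$, put $\mu_j=\E f_j(U)$,
$u_j=f_j-\mu_j$ and $\sigma_j^2=\E|u_j(U)|^2$. Then
$|\mu_j|^2+\sigma_j^2\le1$. The \emph{total variance} is
$V(f)=\sum_j\sigma_j^2$.
\item A set as a subscript denotes a product. Thus
$\mu_S=\prod_{j\in S}\mu_j$, $\sigma_S^2=\prod_{j\in S}\sigma_j^2$,
$u_S(x)=\prod_{j\in S}u_j(x_j)$, and $\E f(U)=\mu_{[n]}$.
\end{itemize}
If $x$ is $2k$-wise uniform and $|S|,|S'|\le k$, then
\begin{equation}\label{eq:orth}
\E\bigl[u_S(x)\overline{u_{S'}(x)}\bigr]=
\begin{cases}\sigma_S^2&\text{if }S=S',\\0&\text{otherwise,}\end{cases}
\end{equation}
because the coordinates in $S\cup S'$ are independent and each $u_j$ has
mean zero.

\subsection{Basic results}

The following statements are all known. The three lemmas have proofs of a
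few lines, which are given in Appendix~\ref{sec:appendix}.

\begin{fact}\label{fact:kwise}
A $k$-wise uniform string of length $n$ over an alphabet of size $2^d$ can
be sampled explicitly with $k\max(d,\lceil\log n\rceil)$ random bits, by
evaluating a random polynomial of degree less than $k$ over a field of
characteristic two.
\end{fact}

\begin{lem}[\cite{FK18}]\label{lem:expand}
Let $a_j=\mu_j+u_j$, for $j\in[n]$, be complex numbers with $|\mu_j|\le1$,
and let $k\ge1$. There are coefficients $c_S$ with $|c_S|\le1$, depending
only on the $\mu_j$, such that
\[
\prod_{j=1}^na_j=\sum_{|S|<k}\mu_{[n]\setminus S}\,u_S
+\sum_{|S|=k}c_S\,u_S\prod_{j>\max S}a_j .
\]
\end{lem}

\begin{lem}[cf.\ \cite{SSS95,BR94}]\label{lem:tail}
Let $k\ge2$ be even and let $W$ be a sum of $k$-wise independent random
variables with values in $[0,1]$. If $\nu=\E W\ge k$, then
$\Pr[W\le\nu/2]\le2(8k/\nu)^{k/2}$.
\end{lem}

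\begin{lem}[cf.\ \cite{GKM18}]\label{lem:inversion}
Suppose $X$ $\delta$-fools Fourier shapes on $\pmo^n$. For every
$v\in\Z^n$ and every set $I$ of $N\ge1$ consecutive integers,
\[
\bigl|\Pr[\ip{v}{X}\in I]-\Pr[\ip{v}{U}\in I]\bigr|\le(1+\ln N)\,\delta .
\]
\end{lem}

\section{A \prg\ for Fourier shapes}\label{sec:main}

This section proves Theorem~\ref{thm:shapes}. We first analyze a single
step, and then iterate it.

\subsection{One step of dimension reduction}

Let $k\ge2$ be even and let $n=mq$. Divide $[n]$ into $m$ blocks of size
$q$. The seed of the step has three independent parts:
\begin{itemize}
\item a $k$-wise uniform function $h:[n]\to[m]$;
\item a $2k$-wise uniform string $y\in\Sigma^n$;
\item a $k$-wise uniform string $p\in[q]^m$, which \emph{reserves} the
$p_r$-th coordinate of block $r$.
\end{itemize}
The step maps $z\in\Sigma^{2m}$ to the string $x\in\Sigma^n$ given by
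\begin{equation}\label{eq:step}
x_j=\begin{cases}
z_{m+r}&\text{if $j$ is the reserved coordinate of block $r$,}\\
y_j\,z_{h(j)}&\text{if $j$ is not reserved.}
\end{cases}
\end{equation}

\begin{lem}\label{lem:step}
Let $q\ge2^{10}$ and $m\ge kq^7$. If $z$ is independent of the seed and
$\delta$-fools Fourier shapes on $\Sigma^{2m}$, then $x$ fools Fourier
shapes on $\Sigma^n$ with error $\delta+\sqrt n\,q^{-k/2}$.
\end{lem}

The proof relies on a bound for hashing alone, which is proved in
Section~\ref{sec:hash}.

\begin{lem}\label{lem:hash}
Let $2\le k\le2m$ with $k$ even, let $h,y$ be as above, and let
$z\in\Sigma^m$ be uniform and independent of them. Put $x'_j=y_jz_{h(j)}$
for all $j\in[n]$. Then every Fourier shape $f$ satisfies
\[
|\E f(x')-\E f(U)|\le\sqrt n\left(\frac{11\,V(f)^2}{km}\right)^{k/4}.
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $f$ be a Fourier shape. For a fixed seed each $x_j$ is a function of
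one coordinate of $z$, so $z\mapsto f(x)$ is a Fourier shape on
$\Sigma^{2m}$. At a cost of $\delta$ we may therefore take $z$ uniform.

Let $T$ be the set of reserved coordinates, and let $f^T$ be $f$ with the
factors in $T$ replaced by $1$. Averaging over $z_{m+1},\dots,z_{2m}$
gives
\begin{equation}\label{eq:factor}
\E[f(x)\mid p]-\E f(U)=\mu_T\cdot\bigl(\E f^T(x')-\E f^T(U)\bigr),
\end{equation}
with $x'$ as in Lemma~\ref{lem:hash} and $T$ held fixed on the right. The
first factor has modulus at most $1$, and the second at most $2$. We show
that one of them is small.

Suppose $V(f)\le8kq^2$. Since $V(f^T)\le V(f)$, Lemma~\ref{lem:hash}
bounds the second factor, for every $p$, by
$\sqrt n\,(704/q^3)^{k/4}\le\sqrt n\,q^{-k/2}$.

Suppose instead that $V(f)>8kq^2$. The sum $W=\sum_{j\in T}\sigma_j^2$ has
one term from each block. These terms are $k$-wise independent and lie in
$[0,1]$, and $\nu=\E W=V(f)/q>8kq$. Also
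$|\mu_T|\le\prod_{j\in T}(1-\sigma_j^2)^{1/2}\le e^{-W/2}$. By
Lemma~\ref{lem:tail},
\[
\E_p|\mu_T|\le\Pr[W\le\nu/2]+e^{-\nu/4}
\le2q^{-k/2}+e^{-2kq}\le3q^{-k/2}.
\]
So the average of \eqref{eq:factor} over $p$ has modulus at most
$6q^{-k/2}\le\sqrt n\,q^{-k/2}$.
\end{proof}

\subsection{Analysis for small variance}\label{sec:hash}

\begin{proof}[Proof of Lemma~\ref{lem:hash}]
Call a set $S\subseteq[n]$ \emph{crowded} if $|S|=k$ and $|h(S)|\le k/2$.
We first show that for every fixed $h$,
\begin{equation}\label{eq:fixedh}
\Bigl|\E_{y,z}f(x')-\E f(U)\Bigr|^2\le n\sum_{S\text{ crowded}}\sigma_S^2 .
\end{equation}
Neither side depends on how the coordinates are numbered, so we may assume
that $h$ is nondecreasing. Note that $x'$ is $2k$-wise uniform, since this
holds for each fixed $z$.

Write $f_{>j}=\prod_{i>j}f_i$, and expand $f(x')$ by
Lemma~\ref{lem:expand}. In the first sum, the empty set contributes
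$\E f(U)$ and all other terms have mean zero by \eqref{eq:orth}. Hence
\[
\E f(x')-\E f(U)=\sum_{|S|=k}c_S\,\E\bigl[u_S(x')f_{>\max S}(x')\bigr].
\]

Only crowded sets contribute to this sum. Indeed, if $|h(S)|\ge k/2+1$,
then at least two buckets contain exactly one element of $S$. One of them,
say $b$, satisfies $b<h(\max S)$. Let $i$ be the element of $S$ in this
bucket. No coordinate after $\max S$ is hashed to $b$, so $z_b$ enters
$u_S(x')f_{>\max S}(x')$ only through the factor $u_i(y_iz_b)$. That
factor averages to zero over $z_b$.

Now group the crowded sets by their largest element. Let
$H_j=\sum c_Su_S$, summed over the crowded $S$ with $\max S=j$. Using
$|f_{>j}|\le1$, Cauchy--Schwarz, and then \eqref{eq:orth}, we get
\[
|\E f(x')-\E f(U)|^2\le\Bigl(\sum_{j=1}^n\E|H_j(x')|\Bigr)^2
\le n\sum_{j=1}^n\E|H_j(x')|^2
= n\sum_{S\text{ crowded}}|c_S|^2\sigma_S^2 ,
\]
which proves \eqref{eq:fixedh}.

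It remains to average over $h$. A crowded set is hashed into some set of
$k/2$ buckets. As $h$ is $k$-wise uniform, a given $k$-element set is
crowded with probability at most
\[
\binom{m}{k/2}\Bigl(\frac{k}{2m}\Bigr)^{k}\le\Bigl(\frac{ek}{2m}\Bigr)^{k/2}.
\]
Also $\sum_{|S|=k}\sigma_S^2\le V(f)^k/k!\le(eV(f)/k)^k$. So the right side
of \eqref{eq:fixedh} has expectation at most
$n\,(e^3V(f)^2/(2km))^{k/2}$. The lemma follows from Jensen's inequality
and $e^3/2<11$.
\end{proof}

\subsection{Putting things together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:shapes}]
By adding unused coordinates, assume that $n$ is a power of two. Let $L$
be the least power of two with $L\ge2\log(n/\eps)$. If $n\le L$, output a
uniform string. Otherwise $n=L2^{\ell_0}$ for an integer $\ell_0\le\log n$.

We generate strings of length $n'=L2^\ell$ by recursion on $\ell$. If
$\ell<80$, use $n'=O(L)$ uniform bits. If $\ell\ge80$, apply the step
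\eqref{eq:step} with
\begin{equation}\label{eq:params}
s=\lfloor\ell/8\rfloor,\qquad q=2^s,\qquad m=n'/q,\qquad
k=2\lceil L/s\rceil,
\end{equation}
and generate $z$ recursively from an independent seed. The length of $z$
is $2m=L2^{\ell'}$, where $\ell'=\ell-s+1\le7\ell/8+2\le0.9\,\ell$. The
number of steps is therefore $O(\log L)$, and it is also at most $\log n$.

\emph{Error.} Since $10\le s\le L$, we have $q\ge2^{10}$, $k\le4L/s\le L$
and $m\ge Lq^7\ge kq^7$. So Lemma~\ref{lem:step} applies, and each step
adds error at most $\sqrt n\,q^{-k/2}\le\sqrt n\,2^{-L}$. The total is at
most $n^{3/2}2^{-L}\le\eps$.

\emph{Seed-length.} By Fact~\ref{fact:kwise}, a step uses
\[
O(k\log n')=O\Bigl(\frac{L}{\ell}\,(\ell+\log L)\Bigr)
=O\Bigl(L+\frac{L\log L}{\ell}\Bigr)
\]
bits. The values of $\ell$ fall geometrically and are at least $80$, so
their reciprocals sum to $O(1)$. The whole seed thus has $O(L\log L)$
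bits. Every step runs in time polynomial in $n$.
\end{proof}

\section{Chernoff bounds and signed majorities}

To reach arbitrary real weights we use a classical fact \cite{MTT61}:
every halfspace on $\pmo^n$ can be written with integer weights of
absolute value $2^{O(n\log n)}$.

\begin{proof}[Proof of Theorem~\ref{thm:majority}]
Let $X$ be the output of the generator of Theorem~\ref{thm:shapes} with
error $\delta=\eps/(Cn^2)$, where $C$ is a large constant. The seed-length
is as claimed.

If $v\in\{-1,0,1\}^n$, then $\ip{v}{x}$ takes at most $2n+1$ values. By
Lemma~\ref{lem:inversion} with $N=1$, the probability of each value is
correct to within $\delta$. The statistical distance is therefore at most
$(2n+1)\delta\le\eps$, and in particular signed majorities are fooled.

A general halfspace is either empty or of the form $\ip{v}{x}\in I$, where
$v\in\Z^n$ and $I$ is a set of $2^{O(n\log n)}$ consecutive integers. By
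Lemma~\ref{lem:inversion} it is fooled with error
$O(n\log n)\,\delta\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chernoff}]
Let $X$ fool halfspaces with error $\eps/2$. Hoeffding's inequality gives
$\Pr[\ip{w}{U}\ge t]\le e^{-t^2/2}$, and hence
$\Pr[\ip{w}{X}\ge t]\le e^{-t^2/2}+\eps/2$. Add the same bound for $-w$.
\end{proof}

\section{Larger alphabets}\label{sec:alphabet}

The step \eqref{eq:step} never enlarges the alphabet. For this reason the
general case costs only $O(\log\log(Mn/\eps))$ further steps in total.

\begin{thm}\label{thm:alphabet}
There is an explicit generator with seed-length
$O(\log(Mn/\eps)\log\log(Mn/\eps))$ that $\eps$-fools Fourier shapes on
$[M]^n$.
\end{thm}

We shrink the alphabet by the table lookup of \cite{GMRTV12,GKM18}. It too
can be analyzed with Lemma~\ref{lem:expand}.

\begin{lem}\label{lem:table}
Let $d\ge8\log n$ be even, $\Sigma=\pmo^d$ and $\Gamma=\pmo^{d/2}$. Let $y$
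be a $2k$-wise uniform string over $\Sigma$, indexed by $[n]\times\Gamma$.
If $z$ is independent of $y$ and $\delta$-fools Fourier shapes on
$\Gamma^n$, then $x=(y_{j,z_j})_{j\in[n]}$ fools Fourier shapes on
$\Sigma^n$ with error $\delta+2^{-dk/8}$.
\end{lem}

\begin{proof}
For fixed $y$, the map $z\mapsto f(x)$ is a Fourier shape, so at a cost of
$\delta$ we take $z$ uniform. Then $\E_zf(x)=\prod_j(\mu_j+\tilde u_j)$,
where $\tilde u_j=|\Gamma|^{-1}\sum_{a\in\Gamma}u_j(y_{j,a})$, and each
factor has modulus at most $1$. Let $0<|S|\le k$. When $\tilde u_S$ or
$|\tilde u_S|^2$ is multiplied out, each term involves at most $2k$
entries of $y$. Their expectations are thus the same as for uniform $y$,
namely $\E\tilde u_S=0$ and $\E|\tilde u_S|^2=\sigma_S^2/|\Gamma|^{|S|}$.
By Lemma~\ref{lem:expand}, the error is at most
$\sum_{|S|=k}\E|\tilde u_S|\le n^k2^{-dk/4}\le2^{-dk/8}$.
\end{proof}

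\begin{proof}[Proof of Theorem~\ref{thm:alphabet}]
Let $L$ be the least power of two with $L\ge C\log(Mn/\eps)$, for a large
constant $C$. We generate symbols of $L$ bits and reduce them modulo $M$,
which costs error at most $Mn2^{-L}$. Pad the length to the least number
of the form $L2^\ell$, $\ell\ge0$, that is at least $n$, and start with
$d=L$. To generate $n'=L2^\ell$ symbols from $\pmo^d$, use the first rule
that applies.
\begin{enumerate}
\item If $d\ge8\log n'$, halve $d$ using Lemma~\ref{lem:table} with
$k=\lceil8L/d\rceil$. This takes $2kd=O(L)$ bits and adds error at most
$2^{-L}$.
\item If $\ell\ge80$, apply the step \eqref{eq:step} with the parameters
\eqref{eq:params}. As $d<8\log n'$, this takes $O(k\log n')$ bits, just as
in Section~\ref{sec:together}. It adds error at most $\sqrt{n'}\,2^{-L}$.
\item Otherwise use $n'd=O(L\log L)$ uniform bits.
\end{enumerate}
The first rule is used at most $\log L$ times. The second is used
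$O(\log L)$ times and takes $O(L\log L)$ bits in all. So the seed-length
is $O(L\log L)$, and the total error is
$O(Mn+\sqrt{nL}\log L)\,2^{-L}\le\eps$. The tables $y$ are never written
out, since each entry needed is one polynomial evaluation.
\end{proof}

\appendix
\section{Proofs from Section~\ref{sec:prelims}}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
We have $\prod_ja_j=\sum_{R\subseteq[n]}\mu_{[n]\setminus R}\,u_R$. Group
the sets $R$ of size at least $k$ by the set $S$ of their $k$ smallest
elements. The group of $S$ sums to $c_Su_S\prod_{j>\max S}(\mu_j+u_j)$,
where $c_S=\prod_{j<\max S,\ j\notin S}\mu_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
In computing $\E(W-\nu)^k$ we may treat the summands as fully independent.
Then $\E e^{\lambda(W-\nu)}\le e^{(e^\lambda-1-\lambda)\nu}\le
e^{\lambda^2\nu}$ for $|\lambda|\le1$. As $k$ is even, $a^k/k!\le\cosh a$
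for real $a$. Taking $\lambda=\sqrt{k/\nu}$ and using
$k!\le e\sqrt k\,(k/e)^k$, we get
\[
\E(W-\nu)^k\le k!\,\lambda^{-k}e^{k}\le e\sqrt k\,(k\nu)^{k/2}.
\]
By Markov's inequality,
$\Pr[W\le\nu/2]\le e\sqrt k\,(4k/\nu)^{k/2}\le2(8k/\nu)^{k/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inversion}]
Let $D(\alpha)=\sum_{a\in I}e^{-2\pi i\alpha a}$. The indicator of the
event $\ip{v}{x}\in I$ equals
\[
\int_{-1/2}^{1/2}D(\alpha)\,e^{2\pi i\alpha\ip{v}{x}}\,d\alpha ,
\]
and $x\mapsto e^{2\pi i\alpha\ip{v}{x}}$ is a Fourier shape for each
$\alpha$. So the error is at most $\delta\int_{-1/2}^{1/2}|D|$. Summing the
geometric series gives $|D(\alpha)|\le\min(N,1/(2|\alpha|))$, and the
integral of this bound is $1+\ln N$.
\end{proof}

\end{document}
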